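\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\SDP}{\mathsf{SDP}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Multi-Way Graph Clustering Below the Logarithmic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of partitioning an $n$-vertex graph into $k$ clusters when no eigen-gap is assumed. The known polynomial-time algorithms have approximation ratio $O(\sqrt{\log n\log k})$, and for polynomially many clusters this is no better than the classical $O(\log n)$. We obtain the ratio $O(\log^{3/4}n)$ for every $k$. The result holds for $k$-way expansion, balanced $k$-partitioning and small-set expansion, with the same slack in the number or size of the clusters as in the earlier work. Our algorithm uses a semidefinite program to reweight the edges, and then performs spectral clustering on the reweighted graph.
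\end{abstract}

\section{Introduction}

The goal of graph clustering is to divide the vertices of a graph into $k$ parts, each of which is only loosely attached to the rest. A standard measure of success is the largest conductance of a part, and its optimal value is the $k$-way expansion $\rho(k)$. Spectral clustering finds a nearly optimal partition when the $(k+1)$-st eigenvalue of the normalised Laplacian is much larger than $\rho(k)$~\cite{PSZ}. Macgregor and Sun~\cite{MS} showed that, for clusters of almost balanced size, a constant ratio between these two quantities is enough. Without such a gap, the eigenvectors need not resemble the optimal clusters. The question behind this line of work therefore remains: how well can one cluster an \emph{arbitrary} graph?

For two clusters, Arora, Rao and Vazirani~\cite{ARV} improved the approximation ratio from $O(\log n)$ to $O(\sqrt{\log n})$. This improvement fades as the number of clusters grows. The known ratio is $O(\sqrt{\log n\log k})$ for balanced $k$-partitioning~\cite{KNS}, for the expansion of sets of measure $1/k$~\cite{BFK}, and for $k$-way expansion~\cite{LM}. At $k=\sqrt n$, say, each of these bounds is of order $\log n$. Our main result improves all three by a power of $\log n$.

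\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1)$. There are $\alpha=O_\eps(\log^{3/4}n)$ and randomised algorithms, running in expected polynomial time, with the following guarantees on every weighted graph with $n$ vertices.
\begin{enumerate}
\item \emph{($k$-way expansion.)} Given $2\le k\le n$, the algorithm returns a partition into at least $(1-\eps)k$ and at most $k$ parts, each of conductance at most $\alpha\cdot\rho(k)$.
\item \emph{(Balanced partitioning.)} Given a divisor $k$ of $n$, the algorithm returns a partition into parts of size at most $(1+\eps)n/k$. Its cut value is at most $\alpha$ times that of the best partition into $k$ equal parts. The parts can be merged into at most $k$ parts of size at most $2n/k$.
\item \emph{(Small-set expansion.)} Given positive vertex weights $\nu$ and $s\ge\min_u\nu(u)$, the algorithm returns a nonempty set $S$ with $\nu(S)\le(1+\eps)s$ and
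\[
\frac{w(S,V\setminus S)}{\nu(S)}\le\alpha\cdot\min_{0<\nu(T)\le s}\frac{w(T,V\setminus T)}{\nu(T)}.
\]
\end{enumerate}
\end{theorem}

These are bicriteria guarantees, as are those of~\cite{KNS,BFK,LM}. They improve on $\sqrt{\log n\log k}$ whenever $\log k$ grows faster than $\sqrt{\log n}$. To the best of our knowledge, they are the first ratios of order $o(\log n)$ for these problems that hold for all $k$ and $s$.

The theorem rests on two results. The first is a smoothing theorem: the vectors returned by the semidefinite program can be moved slightly so that they form an $O(\sqrt{\log n})$-Lipschitz embedding. Every vector moves only a little, so the embedding keeps its high dimension, and this gives a suitably reweighted graph many small eigenvalues.

The second result shows how to use these eigenvalues. Rounding $k$ dimensions with Gaussian vectors costs a factor $\sqrt{\log k}$. We first use the heat kernel of the reweighted graph to cut it into pieces that each hold only $2^{O(t)}$ clusters' worth of vertices, at a cost of about $\sqrt{(\log n)/t}$. Gaussian rounding inside the pieces then costs $O(\sqrt t)$. These two costs add, and $t=\sqrt{\log n}$ makes both of them $O(\log^{1/4}n)$.

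\paragraph{Related work.}
The ratio $O(\log n)$ follows from spreading metrics for balanced partitioning~\cite{ENRS}, and from R\"acke's decomposition for small-set expansion~\cite{Rac}. Krauthgamer, Naor and Schwartz~\cite{KNS} proved that their semidefinite relaxation has integrality gap $\Omega(\log k)$ even for $k=n^{\Omega(1)}$. Their relaxation requires a metric to be spreading. We avoid their lower bound by requiring instead that unit vectors have a small sum of inner products, which is a spectral condition. Louis and Makarychev~\cite{LM} already use a constraint of this kind, and we use their relaxation for $k$-way expansion. Our rounding replaces the orthogonal separators of~\cite{CMM}, whose distortion is the source of the factor $\sqrt{\log n\log k}$ in~\cite{BFK,LM}.

Higher-order Cheeger inequalities~\cite{LOT,LRTV}, recently made sharp by Li~\cite{Li}, give $k$ disjoint sets of conductance $O(\sqrt{\lambda_k\log k})$. Because of the square root, they give no polylogarithmic approximation ratio. Our heat kernel argument adapts that of Arora, Barak and Steurer~\cite{ABS}, in the continuous-time form of O'Donnell and Witmer~\cite{OW}. Reweighted eigenvalues have been studied for vertex expansion in~\cite{KLT}. Finally, Steurer conjectured that vectors of polynomially small correlation admit a much stronger structure theorem than that of~\cite{ARV}, and this was refuted by Ebrahimnejad and Oveis Gharan~\cite{EO}. We use small correlation only to count eigenvalues.

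\section{Preliminaries}

Let $G=(V,E,w)$ be an undirected graph with positive edge weights, no loops, and at most $n$ vertices, where $n\ge3$. We write $E(T)$ for the edges inside $T\subseteq V$, and $w(S,T)$ for the total weight of the edges between $S$ and $T$. For vertex weights $a$, let $a(S)\triangleq\sum_{u\in S}a(u)$. The degree of $u$ is $\deg(u)\triangleq\sum_vw_{uv}$, and $\vol(S)\triangleq\deg(S)$. When all degrees are positive, the conductance of $S$ and the $k$-way expansion of $G$ are
\[
\Phi(S)\triangleq\frac{w(S,V\setminus S)}{\vol(S)},\qquad
\rho(k)\triangleq\min_{\text{partition }S_1,\dots,S_k}\ \max_{i}\Phi(S_i).
\]
For a partition $\mathcal P$, its cut value $\cut(\mathcal P)$ is the total weight of the edges joining different parts. For edge lengths $\ell$, let $\cost(\ell)\triangleq\sum_{\{u,v\}\in E}w_{uv}\ell(u,v)$. Metrics may vanish on distinct points. As usual, we treat solutions of convex programs, eigen-decompositions and Gaussian samples as exact.

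We use two standard rounding tools. The first is the sweep over level sets.

\begin{lemma}\label{lem:sweep}
Let $T\subseteq V$ have positive vertex weights $a$, and let $f:T\to\R_{\ge0}$ be nonzero. Then some nonempty set $S=\{u\in T:f(u)>\theta\}$ with $\theta\ge0$ satisfies
\[
\frac{w(S,T\setminus S)}{a(S)}\le\frac{\sum_{\{u,v\}\in E(T)}w_{uv}|f(u)-f(v)|}{\sum_{u\in T}a(u)f(u)}.
\]
\end{lemma}
\begin{proof}
The numerator and denominator on the right are the integrals over $\theta\ge0$ of those on the left.
\end{proof}

The second is correlated sampling~\cite{KT,Hol}, applied to Gaussian densities.

\begin{lemma}\label{lem:gauss}
Given vectors $\{y_u\}_{u\in T}$ and $\tau>0$, one can sample in expected polynomial time a partition of $T$ such that, for all $u,v\in T$,
\[
\Pr[u,v\text{ are separated}]\le\tau\norm{y_u-y_v},\qquad
\Pr[u,v\text{ are together}]\le e^{-\tau^2\norm{y_u-y_v}^2/8}.
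\]
\end{lemma}
\begin{proof}
Let $p_u$ be the density of $N(\tau y_u,I)$. Repeatedly draw $(g,\theta)$ uniformly from the region $0\le\theta\le\sum_up_u(g)$, and form a new part from the unassigned vertices $u$ with $p_u(g)\ge\theta$. To make one draw, sample $g$ from a uniformly chosen $p_u$ and then sample $\theta$. Each draw captures a given vertex with probability $1/|T|$.

Let $\Delta=\norm{y_u-y_v}$ and $q=\int\min\{p_u,p_v\}=\Pr[|N(0,1)|\ge\tau\Delta/2]$. The first draw that captures $u$ or $v$ captures both with probability $q/(2-q)$. The claims follow from $q\le e^{-\tau^2\Delta^2/8}$ and $2(1-q)\le2\tau\Delta/\sqrt{2\pi}$.
\end{proof}

\section{Encoding the Cluster-Structure into a Lipschitz Embedding}

Suppose that $V$ carries a measure $\mu$ and is partitioned into clusters of measure at most $1$. Map every vertex of the $i$-th cluster to the $i$-th standard basis vector. The following definition records the properties of this map that a semidefinite program can enforce.

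\begin{definition}\label{def:spread}
A \emph{spread embedding} of $V$ consists of unit vectors $x_u\in\R^n$, a metric $d$ on $V$, and weights $\mu(u)\ge0$, such that
\[
\norm{x_u-x_v}^2\le d(u,v)\quad\text{for all }u,v\in V,
\qquad\text{and}\qquad
\sum_{u\in V}\mu(u)\,x_ux_u^\intercal\preceq I.
\]
\end{definition}

An edge of length $d$ may be stretched to length $\sqrt d$ by such an embedding, and this square root is the one in the Cheeger inequality. We show that a small perturbation removes it.

\begin{theorem}[The Smoothing Theorem]\label{thm:smooth}
Let $d$ be a metric on $V$, and let $x_u\in\R^n$ be unit vectors with $\norm{x_u-x_v}^2\le d(u,v)$. For any $\xi\in(0,1]$, one can find in polynomial time unit vectors $y_u\in\R^n$ such that, for all $u,v\in V$,
\[
\norm{y_u-x_u}\le\xi
\qquad\text{and}\qquad
\norm{y_u-y_v}\le\frac{6\sqrt{\ln n}}{\xi}\cdot d(u,v).
\]
\end{theorem}
\begin{proof}
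Let $\Lambda=2\sqrt{2\ln n}/\xi$, and let $g$ be a standard Gaussian vector in $\R^n$. We define
\[
h_u(g)\triangleq\max_{v\in V}\big\{\ip{g}{x_v}-\Lambda d(u,v)\big\},
\qquad
y'_u\triangleq\Ex\left[g\,h_u(g)\right].
\]
The triangle inequality gives $|h_u(g)-h_v(g)|\le\Lambda d(u,v)$. Hence $\ip{e}{y'_u-y'_v}\le\Ex|\ip eg|\cdot\Lambda d(u,v)$ for every unit vector $e$, and so
\begin{equation}\label{eq:lip}
\norm{y'_u-y'_v}\le\Lambda d(u,v).
\end{equation}

Now fix $u$, and let $v^*=v^*(g)$ attain the maximum in $h_u(g)$. The function $h_u$ is Lipschitz and has gradient $x_{v^*}$ almost everywhere. Gaussian integration by parts therefore gives $y'_u=\Ex[x_{v^*}]$, and
\[
\norm{y'_u-x_u}^2\le\Ex\norm{x_{v^*}-x_u}^2\le\Ex\, d(u,v^*).
\]
Since $u$ itself is a candidate for the maximum, we have $\Lambda d(u,v^*)\le\ip g{x_{v^*}-x_u}$. Writing $b_v=x_v-x_u$, we obtain
\[
\frac\Lambda2\, d(u,v^*)\le\ip g{b_{v^*}}-\frac\Lambda2\norm{b_{v^*}}^2
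\le\frac1\Lambda\ln\sum_{v\in V}\exp\left(\Lambda\ip g{b_v}-\frac{\Lambda^2}2\norm{b_v}^2\right).
\]
Every term of the sum has expectation $1$. By Jensen's inequality, $\Ex\,d(u,v^*)\le2\ln n/\Lambda^2=\xi^2/4$, which shows that
\begin{equation}\label{eq:close}
\norm{y'_u-x_u}\le\xi/2.
\end{equation}

The constraints \eqref{eq:lip} and \eqref{eq:close} are convex, and we have shown that they are feasible. We can thus find a solution in polynomial time. Set $y_u=y'_u/\norm{y'_u}$. This moves $y'_u$ by at most $\xi/2$. Normalisation is $2$-Lipschitz on vectors of length at least $1/2$, and $2\Lambda\le6\sqrt{\ln n}/\xi$.
\end{proof}

Theorem~\ref{thm:smooth} is a form of the structure theorem of~\cite{ARV}; see~\cite{Lee,CNR} for the embedding theorems in that line of work. The maximum defining $h_u$ is McShane's formula~\cite{McS}. The feature we need is that $y_u$ stays close to the \emph{given} vector $x_u$. An embedding that merely keeps distant pairs at constant distance could have dimension $O(\log n)$, and would lose the information that there are many clusters.

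\section{Spectral Clustering on a Reweighted Graph}

In this section we round a spread embedding $(x,d,\mu)$. For $\eps\in(0,1)$, the algorithm has three steps:
\begin{enumerate}
\item apply Theorem~\ref{thm:smooth} with $\xi=\sqrt\eps/8$, and choose positive edge lengths $\ell(u,v)\ge\norm{y_u-y_v}$;
\item give each edge the weight $w_{uv}/\ell(u,v)$, and sweep the heat kernel of the resulting graph to obtain coarse clusters of measure $2^{O(\sqrt{\log n})}$;
\item refine every coarse cluster with Lemma~\ref{lem:gauss}.
\end{enumerate}

\begin{theorem}\label{thm:round}
Given a graph $G$, a spread embedding $(x,d,\mu)$ of its vertices, and $\eps\in(0,1)$, one can find in expected polynomial time a partition $\mathcal P$ such that $\mu(P)\le1+\eps$ for every $P\in\mathcal P$, and
\[
\cut(\mathcal P)\le O_\eps(\log^{3/4}n)\cdot\cost(d).
\]
\end{theorem}

The bound does not depend on $\mu(V)$, which plays the role of the number of clusters. If $\cost(d)=0$, then $x$ is constant on every connected component, and the components form the required partition. Otherwise, we let $\bar d=\cost(d)/\sum_{e\in E}w_e$ and take $\ell(u,v)=6\sqrt{\ln n}\,(d(u,v)+\bar d)/\xi$. These lengths are positive, they satisfy $\ell(u,v)\ge\norm{y_u-y_v}$, and
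\begin{equation}\label{eq:costell}
\cost(\ell)=O\left(\sqrt{\log n/\eps}\right)\cdot\cost(d).
\end{equation}

\subsection{Properties of the Smoothed Embedding}

Throughout this subsection we fix a nonempty set $U\subseteq V$ such that $G[U]$ has no isolated vertex. We define
\[
a(u)\triangleq\sum_{v\in U:\,\{u,v\}\in E}w_{uv}\ell(u,v),\qquad A\triangleq a(U),\qquad J\triangleq\lceil\log_2(n+1)\rceil.
\]
We will charge the cost of cutting out a set $S$ to $a(S)$, whereas its size is measured by $\mu(S)$. These two measures can be very different. The first lemma divides $U$ into classes on which one number $r$ controls both: the class has $\mu$-measure $O(r)$, and a constant part of its embedding has variance at most $A/r$ in every direction.

\begin{lemma}\label{lem:classes}
One can find in polynomial time a partition of $U$ into classes $U_0,\dots,U_{J-1}$, some possibly empty, such that the edges between classes have total weight at most $3\lceil\log_2J\rceil A$. Moreover, for every $i$ and $r=2^i$, we have $\mu(U_i)\le18r$, and there are vectors $\{\bar y_u\}_{u\in U_i}$ with
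\[
\norm{\bar y_u}^2\ge\frac13,\qquad
\norm{\bar y_u-\bar y_v}\le\norm{y_u-y_v},\qquad
\sum_{u\in U_i}a(u)\,\bar y_u\bar y_u^\intercal\preceq\frac Ar\, I.
\]
\end{lemma}
\begin{proof}
Let $\Sigma=\sum_{u\in U}a(u)y_uy_u^\intercal$. Its trace is $A$, so its $r$-th largest eigenvalue is at most $A/r$. For $0\le j\le J$, let $\Pi_j$ be the projection onto its top $\min\{2^j-1,n\}$ eigenvectors, and let $q_j(u)=\norm{\Pi_jy_u}^2$. Then $q_0=0$, $q_J=1$, and $|q_j(u)-q_j(v)|\le2\norm{y_u-y_v}$.

We perform a binary search on $j$. We maintain groups of vertices labelled by pairs $i<j$, such that $q_i\le2/3$ and $q_j\ge1/3$ on the group. Initially $U$ has the label $(0,J)$. If $j>i+1$, we take $m=\lfloor(i+j)/2\rfloor$ and a threshold $\theta\in[1/3,2/3]$. The vertices with $q_m(u)\ge\theta$ receive the label $(i,m)$, and the others receive $(m,j)$. A uniformly random $\theta$ cuts an edge with probability at most $6\ell(u,v)$, and we choose the best $\theta$. One level of the search therefore cuts weight at most $6\sum_{\{u,v\}\in E(U)}w_{uv}\ell(u,v)=3A$. There are at most $\lceil\log_2J\rceil$ levels. Let $U_i$ be the final group with label $(i,i+1)$.

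For $u\in U_i$ we have $\norm{\Pi_{i+1}x_u}\ge1/\sqrt3-\xi\ge1/3$. By Definition~\ref{def:spread},
\[
\frac{\mu(U_i)}9\le\sum_{u\in V}\mu(u)\norm{\Pi_{i+1}x_u}^2\le\operatorname{rank}(\Pi_{i+1})\le2r.
\]
Finally, let $\bar y_u=(I-\Pi_i)y_u$. Then $\norm{\bar y_u}^2=1-q_i(u)\ge1/3$, the projection does not increase distances, and $(I-\Pi_i)\Sigma(I-\Pi_i)\preceq(A/r)I$.
\end{proof}

Next we define the reweighted graph. For nonempty $T\subseteq U$ and $f:T\to\R$, let
\[
\norm f_a^2\triangleq\sum_{u\in T}a(u)f(u)^2,\qquad
\mathcal E(f)\triangleq\sum_{\{u,v\}\in E(T)}\frac{w_{uv}}{\ell(u,v)}\big(f(u)-f(v)\big)^2.
\]
The Laplacian associated with this quadratic form is
\[
(\mathcal L_Tf)(u)\triangleq\frac1{a(u)}\sum_{v\in T:\,\{u,v\}\in E}\frac{w_{uv}}{\ell(u,v)}\big(f(u)-f(v)\big).
\]
It is self-adjoint for the inner product weighted by $a$. We denote its eigenvalues by $0=\gamma_1\le\gamma_2\le\cdots$, and its orthonormal eigenfunctions by $\psi_1,\psi_2,\dots$.

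\begin{lemma}\label{lem:count}
Let $T\subseteq U_i$ satisfy $a(T)\ge A/(4J)$, and let $r=2^i$. Then at least $r/(24J)$ eigenvalues of $\mathcal L_T$ are at most $3$.
\end{lemma}
\begin{proof}
Let $c_j=\sum_{u\in T}a(u)\psi_j(u)\bar y_u\in\R^n$. Expanding every coordinate of $\bar y$ in the eigenbasis gives
\[
\sum_j\norm{c_j}^2=\sum_{u\in T}a(u)\norm{\bar y_u}^2\ge\frac{a(T)}3
\]
and
\[
\sum_j\gamma_j\norm{c_j}^2=\sum_{\{u,v\}\in E(T)}\frac{w_{uv}}{\ell(u,v)}\norm{\bar y_u-\bar y_v}^2
\le\sum_{\{u,v\}\in E(T)}w_{uv}\ell(u,v)\le\frac{a(T)}2.
\]
Hence $\sum_{j:\gamma_j\le3}\norm{c_j}^2\ge a(T)/6\ge A/(24J)$. On the other hand, for any unit vector $e$, the Cauchy--Schwarz inequality gives $\ip{c_j}e^2\le\sum_{u\in T}a(u)\ip{\bar y_u}e^2\le A/r$. So every $\norm{c_j}^2$ is at most $A/r$, and the lemma follows.
\end{proof}

The number of small eigenvalues is thus within a factor $O(\log n)$ of $\mu(T)$. We now use them to find one coarse cluster. For $t>0$, we define
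\[
M(t)\triangleq1728\,J\,e^{3t}.
\]

\begin{lemma}\label{lem:one}
Let $T\subseteq U_i$ satisfy $a(T)\ge A/(4J)$. For any $t>0$, one can find in polynomial time a nonempty set $S\subseteq T$ such that
\[
\mu(S)\le M(t)\qquad\text{and}\qquad w(S,T\setminus S)\le2\sqrt{\frac{\ln n}t}\cdot a(S).
\]
\end{lemma}
\begin{proof}
Let $r=2^i$ and $Z(t)=\sum_je^{-t\gamma_j}$. Lemmas~\ref{lem:classes} and~\ref{lem:count} imply that
\begin{equation}\label{eq:Zlarge}
Z(t)\ge\frac{re^{-3t}}{24J}\ge\frac{4\mu(T)}{M(t)}.
\end{equation}
The function $\ln Z$ is convex, $Z(0)\le n$, and $Z(t)\ge1$. Therefore
\begin{equation}\label{eq:Zslope}
-\frac{Z'(t)}{Z(t)}\le\frac{\ln Z(0)-\ln Z(t)}t\le\frac{\ln n}t.
\end{equation}

For $v\in T$, consider the heat kernel
\[
f_v(u)\triangleq\sum_je^{-t\gamma_j/2}\psi_j(v)\psi_j(u).
\]
The off-diagonal entries of $\mathcal L_T$ are nonpositive and its rows sum to zero, so $e^{-t\mathcal L_T/2}$ is a stochastic matrix. Its $(v,u)$ entry is $a(u)f_v(u)$. Thus $f_v(u)=f_u(v)\ge0$ and $\sum_ua(u)f_v(u)=1$. By orthonormality,
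\[
\sum_{v\in T}a(v)\norm{f_v}_a^2=Z(t),\qquad\sum_{v\in T}a(v)\mathcal E(f_v)=-Z'(t).
\]

We truncate $f_v$ at a height determined by $\mu$. Let
\[
\theta_v\triangleq\frac1{M(t)}\sum_{u\in T}\mu(u)f_v(u),\qquad g_v\triangleq\max\{f_v-\theta_v,0\}.
\]
By Markov's inequality, the support of $g_v$ has $\mu$-measure at most $M(t)$. Moreover, $\mathcal E(g_v)\le\mathcal E(f_v)$. The pointwise bound $g_v^2\ge f_v^2-2\theta_vf_v$ gives $\norm{g_v}_a^2\ge\norm{f_v}_a^2-2\theta_v$. By the symmetry of the kernel, $\sum_va(v)\theta_v=\mu(T)/M(t)$, and so \eqref{eq:Zlarge} yields
\[
\sum_{v\in T}a(v)\norm{g_v}_a^2\ge Z(t)-\frac{2\mu(T)}{M(t)}\ge\frac{Z(t)}2.
\]
Together with \eqref{eq:Zslope}, this shows that one of the functions $g_v$, which we call $g$, is nonzero and satisfies $\mathcal E(g)\le(2\ln n/t)\norm g_a^2$. By the Cauchy--Schwarz inequality,
\begin{align*}
\sum_{\{u,v\}\in E(T)}w_{uv}\left|g(u)^2-g(v)^2\right|
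&\le\sqrt{\mathcal E(g)}\cdot\sqrt{\sum_{\{u,v\}\in E(T)}w_{uv}\ell(u,v)\big(g(u)+g(v)\big)^2}\\
&\le\sqrt{\mathcal E(g)}\cdot\sqrt2\,\norm g_a\le2\sqrt{\frac{\ln n}t}\cdot\norm g_a^2.
\end{align*}
Applying Lemma~\ref{lem:sweep} to $g^2$ gives the required set.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:round}}

We first apply Lemma~\ref{lem:one} repeatedly to obtain the coarse partition.

\begin{lemma}\label{lem:coarse}
For any $t>0$, one can find in polynomial time a partition $\mathcal Q$ of $V$ such that $\mu(Q)\le M(t)$ for every $Q\in\mathcal Q$, and
\[
\cut(\mathcal Q)\le O\left(\sqrt{\frac{\log n}t}+\log\log n\right)\cdot\cost(\ell).
\]
\end{lemma}
\begin{proof}
We proceed in phases. Let $U$ be the set of vertices that are unassigned at the start of a phase. We make every isolated vertex of $G[U]$ a singleton part and remove it from $U$. This is allowed because Definition~\ref{def:spread} implies $\mu(u)\le1$. If $U$ is now empty, we stop. Otherwise we define $a$ and $A$ from $U$, keep them fixed during the phase, and apply Lemma~\ref{lem:classes}. For every class we start with $T=U_i$. While $a(T)\ge A/(4J)$, we make the set given by Lemma~\ref{lem:one} a new part and remove it from $T$.

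Consider an edge between two different parts of $\mathcal Q$, and the first phase that assigns one of its endpoints. In that phase the edge either joins two classes, or joins a removed set $S$ to $T\setminus S$. The removed sets are disjoint, so the edges charged to the phase have total weight at most
\[
\left(3\lceil\log_2J\rceil+2\sqrt{\ln n/t}\right)A.
\]
The vertices left at the end of the phase have total $a$-measure less than $J\cdot A/(4J)=A/4$. Passing to an induced subgraph can only decrease $a$. Hence the value of $A$ drops by a factor of at least $4$ in each phase, and it is $2\,\cost(\ell)$ in the first. Summing the geometric series proves the bound. Every phase assigns a vertex, so there are at most $n$ phases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Apply Lemma~\ref{lem:coarse} with $t=\sqrt{\ln n}$, and write $M=M(t)$. Then $\ln M=O(\sqrt{\log n})$ and $\cut(\mathcal Q)=O(\log^{1/4}n)\cdot\cost(\ell)$.

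We call a part \emph{large} if its measure exceeds $1+\eps$. In each round, we split every large part by applying Lemma~\ref{lem:gauss} to the vectors $y_u$ with
\[
\tau\triangleq\sqrt{\frac{128}\eps\ln\frac{4M}\eps}=O_\eps(\log^{1/4}n).
\]
We claim that a vertex $u$ of a large part lies in a large part after the round with probability at most $1/2$.

Let $B=\{v\in V:\norm{x_u-x_v}\le\sqrt\eps/2\}$. Every $v\in B$ satisfies $\ip{x_u}{x_v}\ge1-\eps/8$. Definition~\ref{def:spread} gives $\sum_v\mu(v)\ip{x_u}{x_v}^2\le1$, and so
\[
\mu(B)\le(1-\eps/8)^{-2}\le1+\eps/2.
\]
Every $v\notin B$ satisfies $\norm{y_u-y_v}\ge\sqrt\eps/2-2\xi=\sqrt\eps/4$. Such a vertex stays with $u$ with probability at most $e^{-\tau^2\eps/128}=\eps/(4M)$. The current part has measure at most $M$. Hence the vertices outside $B$ that stay with $u$ have expected measure at most $\eps/4$, and the claim follows from Markov's inequality.

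By the claim, no large part remains after $O(\log n)$ rounds in expectation. An edge inside a large part is cut in the current round with probability at most $\tau\ell(u,v)$, and it remains inside a large part with probability at most $1/2$. It is therefore cut in some round with probability at most $2\tau\ell(u,v)$. By \eqref{eq:costell}, the final partition $\mathcal P$ satisfies
\[
\Ex[\cut(\mathcal P)]\le\cut(\mathcal Q)+2\tau\,\cost(\ell)=O_\eps(\log^{3/4}n)\cdot\cost(d).
\]
We repeat the refinement until the cut value is at most twice the middle expression. This takes at most two trials in expectation.
\end{proof}

We remark that skipping the coarse step, and taking $M=\max\{\mu(V),2\}$, gives the familiar factor $O_\eps(\sqrt{\log n\log M})$. At the other extreme, the coarse step alone with $t=(\beta/3)\ln n$ gives parts of measure $O(n^\beta\log n)$. For any fixed $\beta>0$, it loses only a factor $O(\sqrt{\log n}\log\log n)$.

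\section{Beyond Well-Clustered Graphs}

In this section we derive Theorem~\ref{thm:main}. All three relaxations assign a vector $z_u$ to every vertex and minimise
\[
\SDP\triangleq\sum_{\{u,v\}\in E}w_{uv}\norm{z_u-z_v}^2.
\]
They all require that the squared Euclidean distance is a metric on $\{z_u\}_{u\in V}\cup\{0\}$. This condition holds whenever any two of the vectors are equal or orthogonal. Writing $m_u\triangleq\norm{z_u}^2$, it implies that
\begin{equation}\label{eq:tri}
0\le\ip{z_u}{z_v}\le\min\{m_u,m_v\}
\qquad\text{and}\qquad
|m_u-m_v|\le\norm{z_u-z_v}^2.
\end{equation}

\subsection{From Semidefinite Programs to Spread Embeddings}

Let $V'=\{u:m_u>0\}$. For $f:V\to\R$, let $\TV(f)\triangleq\sum_{\{u,v\}\in E}w_{uv}|f(u)-f(v)|$. For $P\subseteq V'$, let $f_P$ be the function that equals $m_u$ on $P$ and is zero elsewhere. The next lemma combines Theorem~\ref{thm:round} with the normalisation of~\cite{CMM}.

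\begin{lemma}\label{lem:sdp}
Suppose that the weights $\mu\ge0$ on $V'$ satisfy
\begin{equation}\label{eq:row}
\sum_{v\in V'}\mu(v)\,\frac{\ip{z_u}{z_v}}{\max\{m_u,m_v\}}\le1\qquad\text{for all }u\in V'.
\end{equation}
Then, for any $\delta\in(0,1)$, one can find in expected polynomial time a partition $\mathcal P$ of $V'$ such that $\mu(P)\le1+\delta$ for every $P\in\mathcal P$, and
\[
\sum_{P\in\mathcal P}\TV(f_P)\le\alpha_\delta\cdot\SDP,\qquad\text{where }\alpha_\delta=O_\delta(\log^{3/4}n).
\]
\end{lemma}
\begin{proof}
For $u\in V'$, let $x_u$ be the square-integrable function on $[0,\infty)$ that equals $z_u$ on $[0,1/m_u]$ and is zero afterwards. Then
\[
\ip{x_u}{x_v}=\frac{\ip{z_u}{z_v}}{\max\{m_u,m_v\}}.
\]
So the $x_u$ are unit vectors, and we can realise them in $\R^n$ from their Gram matrix. The function $d(u,v)=\norm{x_u-x_v}^2$ is an integral of metrics, and hence is a metric. If $m_u\ge m_v$, then \eqref{eq:tri} gives
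\begin{equation}\label{eq:norm}
m_u\,d(u,v)=2\big(m_u-\ip{z_u}{z_v}\big)\le2\norm{z_u-z_v}^2.
\end{equation}
The matrix with entries $\ip{x_u}{x_v}\mu(v)$ is nonnegative, and its row sums are at most $1$ by \eqref{eq:row}. Its spectral radius is therefore at most $1$. It has the same nonzero eigenvalues as $\sum_u\mu(u)x_ux_u^\intercal$, so $(x,d,\mu)$ is a spread embedding of $V'$.

Apply Theorem~\ref{thm:round} to $G[V']$ with the edge weights $w'_{uv}=w_{uv}\min\{m_u,m_v\}$. By \eqref{eq:norm}, the cost of $d$ under these weights is at most $2\,\SDP$. An edge contributes $w_{uv}|m_u-m_v|$ to $\sum_P\TV(f_P)$, and a further $2w'_{uv}$ if it joins two different parts. The first contributions sum to at most $\SDP$ by \eqref{eq:tri}. The second sum to $O_\delta(\log^{3/4}n)\cdot\SDP$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Statement 1]
Following~\cite{LM}, we impose the constraints
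\[
\sum_{u\in V}\deg(u)\norm{z_u}^2=k,\qquad\sum_{v\in V}\deg(v)\ip{z_u}{z_v}\le1\quad\text{for all }u\in V.
\]
Let $S_1,\dots,S_k$ be a partition that achieves $\rho(k)$, and let $e_1,\dots,e_k$ be orthonormal. Setting $z_u=e_i/\sqrt{\vol(S_i)}$ for $u\in S_i$ is feasible and has value $\sum_i\Phi(S_i)$. Hence an optimal solution has $\SDP\le k\rho(k)$. The weights $\mu(u)=\deg(u)m_u$ sum to $k$ and satisfy \eqref{eq:row}. We apply Lemma~\ref{lem:sdp} with $\delta=\eps/6$.

As long as two parts have measure less than $1/2$, we merge them. This does not increase $\sum_P\TV(f_P)$. At most one part of measure less than $1/2$ remains, and we discard it. The number of other parts is at least
\[
\frac{k-1/2}{1+\delta}>k-\frac12-\delta k.
\]
At most $\delta k$ of them have $\TV(f_P)>\alpha_\delta\SDP/(\delta k)$, and we discard these as well. Every remaining part has $\sum_u\deg(u)f_P(u)=\mu(P)\ge1/2$. By Lemma~\ref{lem:sweep} with $T=V$, it contains a nonempty set of conductance at most
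\[
\phi\triangleq2\alpha_\delta\,\rho(k)/\delta.
\]
Keeping at most $k$ of these sets, we obtain disjoint sets $A_1,\dots,A_q$ with $k-1/2-2\delta k<q\le k$. We number them in order of increasing volume.

It remains to cover all the vertices, which we do as in~\cite{LOT,LM}. Let $b=\lceil\delta k\rceil$. We have $b\le q$: for $k=2$ this holds because $b=1$ and $q\ge1$, and for $k\ge3$ because $q>2k/3-1/2\ge k/6+1>b$. We return $A_1,\dots,A_{q-b}$ together with the complement $R$ of their union. Since $R$ contains the $b$ largest sets,
\[
\Phi(R)\le\frac{\phi\sum_{i\le q-b}\vol(A_i)}{\sum_{i>q-b}\vol(A_i)}\le\frac{k\phi}b\le\frac\phi\delta.
\]
The number of parts is $q-b+1$, which is at most $k$ and greater than $k-1/2-3\delta k$. If $3\delta k\ge1/2$, this is at least $(1-\eps)k$. Otherwise it is an integer greater than $k-1$, and so equals $k$.
\end{proof}

\begin{proof}[Proof of Statement 2]
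We impose $\norm{z_u}^2=1$ and $\sum_v\ip{z_u}{z_v}\le n/k$ for all $u$. Mapping the parts of an optimal partition to orthonormal vectors shows that $\SDP$ is at most twice the optimal cut value. The weights $\mu(u)=k/n$ satisfy \eqref{eq:row}. Lemma~\ref{lem:sdp} with $\delta=\eps$ gives parts of size at most $(1+\eps)n/k$, and here $\sum_P\TV(f_P)=2\,\cut(\mathcal P)$.

For the last claim, merge any two parts whose union has size at most $2n/k$, until no such pair is left. If at least two parts remain, their average size exceeds $n/k$. Hence there are at most $k$ parts.
\end{proof}

\begin{proof}[Proof of Statement 3]
We impose the constraints
\[
\sum_{u\in V}\nu(u)\norm{z_u}^2=1,\qquad\sum_{v\in V}\nu(v)\ip{z_u}{z_v}\le s\norm{z_u}^2\quad\text{for all }u\in V.
\]
Let $T$ be an optimal set and $e$ a unit vector. Setting $z_u=e/\sqrt{\nu(T)}$ on $T$ and $z_u=0$ elsewhere is feasible, and so $\SDP\le w(T,V\setminus T)/\nu(T)$. The weights $\mu=\nu/s$ satisfy \eqref{eq:row}, and we apply Lemma~\ref{lem:sdp} with $\delta=\eps$. Since $\sum_P\sum_u\nu(u)f_P(u)=1$, some part satisfies
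\[
\TV(f_P)\le\alpha_\eps\cdot\SDP\cdot\sum_u\nu(u)f_P(u).
\]
Lemma~\ref{lem:sweep}, applied on $V$ with the weights $\nu$, gives a nonempty $S\subseteq P$ with $w(S,V\setminus S)\le\alpha_\eps\SDP\cdot\nu(S)$. Finally, $\nu(S)\le s\,\mu(P)\le(1+\eps)s$.
\end{proof}

\section{Future Work}

We do not know whether the exponent $3/4$ is optimal for these relaxations. Our ratio is the product of a factor $\sqrt{\log n}$ from smoothing and a factor $\log^{1/4}n$ from rounding. A better bound would follow if one could show that no graph makes both steps lose this much. Our guarantees also allow a slack of $\eps$ in the number or size of the clusters, and so they do not improve the ratio $O(\log n)$ for exact minimum bisection~\cite{Rac}. Finally, the factor $\sqrt{\log n\log k}$ also appears for unique games with $k$ labels~\cite{CMM}. There every vertex imposes its own constraint on the clusters, and it would be interesting to know whether the heat kernel argument extends to that setting.

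\end{document}
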